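# Global solutions and generic well-posedness for the cubic Schrödinger equation below the scaling threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing cubic Schrödinger equation on $\mathbb R^3$ has a global scattering solution for every $L^2$ datum of finite variance. No smallness, symmetry, randomness or Sobolev regularity is assumed. The solution is unique and depends continuously on the datum on a dense $G_\delta$ set, which also has full measure for Wiener randomizations of localized functions. For a generic localized datum in $H^s$, $0<s<\frac12$, the regularized solutions are unbounded in $H^s$, as in the work of Camps and Gassot, and yet they converge in $H^{s/17}$ uniformly in time. The main step is an $L^3_{t,x}$ estimate that involves no derivative of the datum. It comes from Serre's inequality for positive tensors, applied to a coarse-grained mass–momentum tensor.

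## 1. Introduction

This paper concerns the defocusing equation
$$
i\partial_tu+\Delta u=|u|^2u,\qquad (t,x)\in\mathbb R_+\times\mathbb R^3. \tag{NLS}
$$
The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves the $\dot H^{1/2}$ norm. The Cauchy problem is locally well-posed in $H^s$ for $s\ge\frac12$ [CW] and ill-posed for $s<\frac12$ [CCT].

Below this threshold, the natural way to look for a solution is to regularize the datum. Fix $\rho\in C_c^\infty(\mathbb R^3;[0,1])$ of integral one, set $\rho_\varepsilon=\varepsilon^{-3}\rho(\cdot/\varepsilon)$, and let $u^\varepsilon$ be the global smooth solution with datum $\rho_\varepsilon*u_0$. Camps and Gassot [CG] showed that $u^\varepsilon$ diverges in $H^s$ for a dense $G_\delta$ set of data. This leaves two basic questions. Does (NLS) have a solution for such data? Does $u^\varepsilon$ converge in a weaker norm?

We address both questions for data of finite variance. Set
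$$
X=\{f:\ \langle x\rangle f\in L^2(\mathbb R^3)\},\qquad X^s=X\cap H^s(\mathbb R^3).
$$
These spaces are scaling-supercritical for $s<\frac12$, and $X$ contains every compactly supported $L^2$ function. As usual in weighted spaces, continuity in time is imposed on the profile $\tilde u(t)=e^{-it\Delta}u(t)$.

**Definition 1.1 (Solutions).** A *solution* with datum $u_0\in X$ is a function $u$ such that $\tilde u\in C([0,\infty);X)$, $\tilde u(0)=u_0$, and (NLS) holds in the sense of distributions for $t>0$. For two solutions we write
$$
d(u,v)=\sup_{t\ge0}\|\tilde u(t)-\tilde v(t)\|_X .
$$

The nonlinearity makes sense because $\|u(t)\|_{L^6}\lesssim t^{-1}\|x\tilde u(t)\|_{L^2}$. The definition contains no auxiliary norm and no energy inequality. If $u_0\in H^1\cap X$, the classical global solution is a solution in this sense [Caz, §6.5]. This applies in particular to $u^\varepsilon$.

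**Ill-posedness issues.** Norm inflation below the scaling exponent is due to Christ, Colliander and Tao [CCT]. Alazard and Carles [AC] showed that data tending to zero in $H^s$ can produce solutions that are unbounded in $H^\sigma$ for every $\sigma>s/(\frac32-s)$. Following Sun and Tzvetkov [ST], Camps and Gassot obtained inflation for the regularizations of a fixed datum; see also [CaG]. We use their result in the following form, with all bubbles centered at the origin.

**Theorem 1.2** ([CG, Theorem 1.4, Remark 2.2, Definition 2.3]). *Let $0<s<\frac12$. There are smooth functions $b_k$ supported in the unit ball, with $\sum_k\|b_k\|_{H^s}<\infty$, that have the following property. If $u_0=\phi+\sum_{k\ge k_0}b_k$ with $\phi\in C_c^\infty$ and $k_0\geq1$, then $\|u^{\varepsilon_n}(t_n)\|_{H^s}\to\infty$ for some $\varepsilon_n\to0$ and $t_n\to0$.*

**Known solutions at supercritical regularity.** Most positive results are probabilistic. Let $\vartheta\in C_c^\infty(\mathbb R^3)$ satisfy $\sum_{k\in\mathbb Z^3}\vartheta(\cdot-k)=1$, and let $g_k$ be independent standard complex Gaussian variables. The Wiener randomization of $f$ is
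$$
f^\omega=\sum_{k\in\mathbb Z^3}g_k(\omega)\,\vartheta(D-k)f.
$$
Almost sure local well-posedness holds for $f\in H^s$ with $s>\frac14$ [BOP], and in fact with $s>0$ [CFU]. For $s>\frac14$, the convergence of $u^\varepsilon$ is proved in [CG]. Large radial random data scatter when $s$ is close to $\frac12$ [Ca, SSW], and weighted random data are studied in [PRT]. Deterministic results cover special data, such as radial data whose rough part is outgoing and supported away from the origin [BDSW].

Compactness gives global weak solutions for all data in the energy space [GV2]. In the mass-critical case in high dimension it does so for all data in $L^2$ [Ta]. The generalized solutions of [Ch, Pe] are of a different nature, since their nonlinearity is defined by a limiting procedure. To our knowledge, no existence theorem for (NLS) covers all compactly supported data in $H^s$ for any $s<\frac12$.

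**The pseudo-conformal law.** Smooth solutions conserve their mass and satisfy [GV1]
$$
\|x\tilde u(t)\|_{L^2}^2+2t^2\|u(t)\|_{L^4}^4+2\int_0^t t'\|u(t')\|_{L^4}^4\,dt'=\|xu_0\|_{L^2}^2. \tag{1.1}
$$
For $u_0\in X$, a subsequence of $u^\varepsilon$ therefore converges weakly for $t>0$. The difficulty is to connect the limit with $u_0$. The identity (1.1) gives only $\|u(t)\|_{L^3}^3\lesssim t^{-1}$, which is not integrable at $t=0$. It does not prevent the datum from being lost in an initial layer.

**Main results.** The first theorem shows that this never happens.

**Theorem 1.3 (Global existence for all data).** *Every $u_0\in X$ is the datum of at least one solution. Moreover, the following hold.*

1. *Every solution conserves its mass and satisfies (1.1). It scatters, in the sense that $\tilde u(t)$ converges in $X$ as $t\to\infty$. With an absolute constant $C$,*
$$
\int_0^T\!\!\int_{\mathbb R^3}|u|^3\,dx\,dt\le C\,T^{1/8}\,\|u_0\|_X^{9/4},\qquad 0<T\le1. \tag{1.2}
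$$
2. *If $u_n$ are solutions and $u_n(0)\to u_0$ in $X$, then a subsequence converges for the distance $d$ to a solution with datum $u_0$.*
3. *Let $0<s<\frac12$ and $0\le\sigma<s/(16+s)$. The solutions with data in a bounded subset of $X^s$ form a bounded subset of $L^\infty(\mathbb R_+;H^\sigma)$.*

By (1.2), the nonlinearity is integrable up to $t=0$, so every solution satisfies Duhamel's formula in the sense of distributions.

Let $\mathcal G\subset X$ be the set of data that have exactly one solution.

**Theorem 1.4 (Generic well-posedness).** *Let $0<s<\frac12$.*

1. *Let $u_0\in\mathcal G$ have solution $u$. If $u_n$ are any solutions with $u_n(0)\to u_0$ in $X$, then $d(u_n,u)\to0$. If also $u_0\in X^s$, then $u^\varepsilon\to u$ in $L^\infty(\mathbb R_+;H^{s/17})$ as $\varepsilon\to0$.*
2. *The set $\mathcal G$ is a dense $G_\delta$ subset of $X$, and $\mathcal G\cap X^s$ is a dense $G_\delta$ subset of $X^s$.*
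3. *If $\langle x\rangle^2f\in H^s$, then $f^\omega\in\mathcal G$ almost surely.*
4. *There is a dense $G_\delta$ subset $\mathcal P$ of $X^s$, contained in $\mathcal G$, such that for all $u_0\in\mathcal P$ and $T>0$,*
$$
\sup_{0\le t\le T}\|u(t)\|_{H^s}=\infty,\qquad \lim_{\varepsilon\to0}\ \sup_{0\le t\le T}\|u^\varepsilon(t)\|_{H^s}=\infty .
$$

We comment on the method and on the scope of these statements.

*The space-time estimate.* Solutions that nearly saturate the bound $\|u(t)\|_{L^3}^3\lesssim t^{-1}$ would have to keep their mass on a set of very small volume, against the defocusing pressure. Serre's compensated integrability [Se1] rules out such behavior in gas dynamics, where he also combined it with projective changes of variables [Se2]. It does not apply directly to (NLS), because the momentum flux contains a dispersive term without a sign. We average the mass–momentum tensor at a scale where this term is an admissible source. Serre's inequality then controls the cubes of that scale which carry much mass, and Sobolev's inequality controls the others.

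*Earlier ideas that we use.* After the pseudo-conformal transformation, the Cauchy problem becomes a final data problem whose coupling constant grows in time. The compactness scheme is the one used for mass-subcritical final data problems by Nakanishi [Na] and by Holmer and Tzirakis [HT], with ideas going back to Tsutsumi and Yajima [TY]. The uniqueness proof is a relative energy argument, as in Struwe [St]. Deducing generic uniqueness from uniqueness on a dense set follows Lions' treatment of the Euler equations [Li].

*Loss of regularity.* Theorem 1.3(3) shows that the loss found in [AC] is only partial for localized data. We make no claim that the exponents $\frac18$ and $s/(16+s)$ are optimal. In Theorem 1.4(4), inflation occurs along the whole family $\varepsilon\to0$, whereas [CG, Remark 2.5] obtains it along a sequence.

*Limitations.* The proof uses the weight, the defocusing sign and the cubic power. It does not treat all of $H^s(\mathbb R^3)$, and it does not give uniqueness for every datum in $X$.

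**Conclusion.** When convergence is measured in $H^s$, Baire category and measure give opposite answers [CG]. For localized data they agree once the norm is weakened: the well-posedness set $\mathcal G$ is both residual and of full measure. For generic data, the inflation of the regularized solutions reflects a property of their limit, a unique global solution whose $H^s$ norm is unbounded near $t=0$.

**Outline of the paper.** Section 2 proves Theorem 1.3. We change variables in §2.1, prove the space-time estimate in §2.2, construct solutions in §2.3 and bound their regularity in §2.4. Section 3 proves Theorem 1.4. We establish a uniqueness criterion in §3.1, verify it for random data in §3.2, and conclude in §3.3.

## 2. Global solutions for data of finite variance

We write $F(z)=|z|^2z$, $\|\cdot\|_q=\|\cdot\|_{L^q(\mathbb R^3)}$ and $\langle a,b\rangle=\int a\bar b$. The Fourier transform is unitary.

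### 2.1. Pseudo-conformal variables

Define $U$ by
$$
u(t,x)=(it)^{-3/2}e^{i|x|^2/4t}\,\overline{U(\tau,y)},\qquad \tau=\frac1t,\quad y=\frac xt .
$$
Then (NLS) for $t>0$ is equivalent to
$$
i\partial_\tau U+\Delta U=\tau F(U) \tag{2.1}
$$
for $\tau>0$, and
$$
\|u(t)\|_q=\tau^{\frac32-\frac3q}\|U(\tau)\|_q. \tag{2.2}
$$
Set $\tilde U(\tau)=e^{-i\tau\Delta}U(\tau)$. The formula for the free propagator gives
$$
\tilde U(\tau)=\mathcal C\tilde u(t),\qquad \mathcal Cf(y):=2^{-3/2}\,\overline{\hat f(y/2)}.
$$
We have $\|\mathcal Cf\|_2=\|f\|_2$ and $\|\nabla\mathcal Cf\|_2=\frac12\|xf\|_2$, so $\mathcal C$ is an antilinear isomorphism from $X$ onto $H^1$.

Equation (2.1) is energy-subcritical and has a smooth coefficient, so the standard $H^1$ theory applies [Caz, Chapter 4]. A datum in $H^1$ at any time $\tau_0\ge0$ generates a local solution, continuous in $H^1$ and unique in $L^\infty_{\rm loc}H^1$. Its mass is conserved, and
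$$
E(\tau):=\|\nabla U\|_2^2+\frac\tau2\|U\|_4^4\qquad\text{satisfies}\qquad E'(\tau)=\frac12\|U\|_4^4 .
$$
Since $0\le E'\le E/\tau$, the solution extends to $C([0,\infty);H^1)$.

The solutions of Definition 1.1 thus correspond exactly to the solutions of (2.1) such that
$$
\tilde U(\tau)\to\psi:=\mathcal Cu_0\quad\text{in }H^1\text{ as }\tau\to\infty. \tag{2.3}
$$
We then set $\tilde U(\infty)=\psi$. The continuity of $\tilde U$ at $\tau=0$ is the scattering statement of Theorem 1.3.

**Lemma 2.1 (Conservation laws).** *If $U$ solves (2.1) and satisfies (2.3), then $\|U(\tau)\|_2=\|\psi\|_2$ and*
$$
\|\nabla U(\tau)\|_2^2+\frac\tau2\|U(\tau)\|_4^4+\frac12\int_\tau^\infty\|U\|_4^4\,d\tau'=\|\nabla\psi\|_2^2 . \tag{2.4}
$$

*Proof.* The first claim is immediate. By the dispersive estimate and density, $\|e^{i\tau\Delta}\psi\|_4\to0$. Hence $\|U(\tau)\|_4\to0$ by (2.3), and $E(\tau)/\tau\to0$. Since $(E/\tau)'=-\tau^{-2}\|\nabla U\|_2^2$, we get
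$$
E(\tau)=\tau\int_\tau^\infty\|\nabla U(\tau')\|_2^2\,\frac{d\tau'}{\tau'^2}\longrightarrow\|\nabla\psi\|_2^2\qquad(\tau\to\infty).
$$
Integrating $E'$ from $\tau$ to $\infty$ gives (2.4). ∎

In the original variables, (2.4) is (1.1).

### 2.2. The space-time estimate

We first recall Serre's inequality, together with his proof. The divergence of a matrix field is taken row by row.

**Lemma 2.2** ([Se1]). *Let $A\in L^1(\mathbb R^4)$ take values in the nonnegative symmetric $4\times4$ matrices, and suppose that $\operatorname{Div}A$ is a finite measure. Then*
$$
\int_{\mathbb R^4}(\det A)^{1/3}\le C\,\|\operatorname{Div}A\|_{\mathcal M}^{4/3}.
$$

*Proof.* By truncation, convolution and Fatou's lemma, we may assume that $A\in C_c^\infty$. Let $g=(\det A)^{1/3}$, assume that $g\not\equiv0$, and let $B_r$ be the ball centered at the origin of volume $\int g$. By the theorems of Brenier and McCann [Br, Mc], there is a convex function $\varphi$ with $|\nabla\varphi|\le r$ whose pointwise Hessian satisfies $\det D^2\varphi=g$ almost everywhere on $\{g>0\}$. The arithmetic–geometric mean inequality gives, on this set,
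$$
g=(\det A\,\det D^2\varphi)^{1/4}\le\tfrac14\operatorname{tr}(AD^2\varphi).
$$
The distributional Hessian of $\varphi$ dominates the pointwise one. Integrating by parts therefore gives $\int g\le\frac r4\|\operatorname{Div}A\|_{L^1}$. Since $r=c(\int g)^{1/4}$, the lemma follows. ∎

The next proposition is the core of the paper. It allows a forcing term, which is needed in Section 3.

**Proposition 2.3.** *Let $\theta\ge1$ and $I=[\theta,2\theta]$. Suppose that $W\in C(I;H^1)$ and $h\in L^1(I;L^2)$ satisfy*
$$
i\partial_\tau W+\Delta W=\tau F(W)+h,\qquad \sup_I\|W\|_{H^1}^2+\|h\|_{L^1(I;L^2)}^2\le Y .
$$
*Then, with an absolute constant $C$,*
$$
\int_I\|W(\tau)\|_3^3\,d\tau\le C\,\theta^{3/8}\,Y^{9/8}. \tag{2.5}
$$

*Proof.* **Step 1: local conservation laws.** Set
$$
m=|W|^2,\qquad j=2\operatorname{Im}(\overline W\nabla W),\qquad K_{kl}=4\operatorname{Re}(\partial_k\overline W\,\partial_lW),\qquad p=\tau|W|^4 .
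$$
If $i\partial_\tau W+\Delta W=H$, a direct computation gives
$$
\partial_\tau m+\operatorname{div}j=2\operatorname{Im}(\overline WH),
$$
$$
\partial_\tau j+\operatorname{Div}K=\nabla\Delta m+4\operatorname{Re}(\overline H\nabla W)-2\nabla\operatorname{Re}(\overline WH).
$$
By convolution in $y$, these identities hold in the sense of distributions whenever $W\in C(I;H^1)$ and $H\in L^1(I;L^2)$. This applies to $H=\tau F(W)+h$, because $H^1\subset L^6$. Using $4\operatorname{Re}(\overline{F(W)}\nabla W)=\nabla|W|^4$, we obtain
$$
\begin{aligned}
\partial_\tau m+\operatorname{div}j&=2\operatorname{Im}(\overline Wh),\\
\partial_\tau j+\operatorname{Div}(K+p\,\mathrm{Id})&=\nabla\Delta m+4\operatorname{Re}(\overline h\nabla W)-2\nabla\operatorname{Re}(\overline Wh).
\end{aligned} \tag{2.6}
$$

**Step 2: coarse-graining.** Fix a nonnegative $\eta\in C_c^\infty(\mathbb R^3)$ with $\eta\ge1$ on $[-1,1]^3$. Let
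$$
R=\theta^{1/3},
$$
and denote by a subscript $R$ the convolution in $y$ with $R^{-3}\eta(\cdot/R)$. Define on $\mathbb R^4$
$$
A=\mathbf 1_I(\tau)\begin{pmatrix}m_R&j_R^{\mathsf T}\\ j_R&K_R+p_R\,\mathrm{Id}\end{pmatrix}.
$$
This matrix field is integrable. The matrix with blocks $m,j,K$ is the real Gram matrix of the four complex numbers $(W,-2i\nabla W)$. It is therefore nonnegative, and so is its convolution. Hence $A\ge0$. Where $m_R>0$, the Schur complement of $m_R$ in $A$ is at least $p_R\,\mathrm{Id}$. Consequently
$$
\det A\ge m_R\,p_R^3\qquad\text{on }I\times\mathbb R^3 .
$$

By (2.6), the measure $\operatorname{Div}A$ has three parts.

- The jumps at the endpoints of $I$ have total mass $\lesssim\sup_I(\|m\|_1+\|j\|_1)\lesssim Y$.
- The term $\nabla\Delta m_R$ has total mass $\lesssim\theta R^{-3}\sup_I\|m\|_1\le Y$.
- The terms containing $h$ have total mass $\lesssim(1+R^{-1})\,Y^{1/2}\|h\|_{L^1L^2}\lesssim Y$.

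Lemma 2.2 yields
$$
\int_I\int_{\mathbb R^3}m_R^{1/3}\,p_R\,dy\,d\tau\lesssim Y^{4/3}.
$$

Tile $\mathbb R^3$ by cubes $Q$ of side $R$, and set $M_Q(\tau)=\int_Q|W|^2$. For $y\in Q$ we have $m_R\ge R^{-3}M_Q$ and $p_R\ge\theta R^{-3}\int_Q|W|^4$. Since $\theta R^{-1}=\theta^{2/3}$, it follows that
$$
\int_I\sum_QM_Q^{1/3}\int_Q|W|^4\,dy\,d\tau\lesssim\theta^{-2/3}Y^{4/3}. \tag{2.7}
$$

**Step 3: heavy and light cubes.** Let $\mu>0$. Call $Q$ *heavy* at time $\tau$ if $M_Q(\tau)\ge\mu$, and *light* otherwise. By Cauchy–Schwarz and (2.7),
$$
\int_I\sum_{Q\text{ heavy}}\int_Q|W|^3\lesssim(\theta Y)^{1/2}\big(\mu^{-1/3}\theta^{-2/3}Y^{4/3}\big)^{1/2}=\theta^{1/6}\mu^{-1/6}Y^{7/6}.
$$
Since $R\ge1$, Sobolev's inequality $\|W\|_{L^6(Q)}\lesssim\|W\|_{H^1(Q)}$ holds with an absolute constant. On a light cube, Hölder's inequality then gives
$$
\int_Q|W|^3\lesssim M_Q^{3/4}\|W\|_{H^1(Q)}^{3/2}\le\mu^{1/2}\|W\|_{H^1(Q)}^2 .
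$$
The light cubes thus contribute at most $C\theta\mu^{1/2}Y$. For $\mu=\theta^{-5/4}Y^{1/4}$, both contributions are bounded by $C\theta^{3/8}Y^{9/8}$. ∎

Let $U$ correspond to a solution $u$. By Lemma 2.1, Proposition 2.3 applies to $W=U$ with $h=0$ and $Y=\|\psi\|_{H^1}^2$. Summing over the intervals $[2^k\theta,2^{k+1}\theta]$, $k\ge0$, and using (2.2), we find
$$
\int_0^{1/\theta}\|u\|_3^3\,dt=\int_\theta^\infty\tau^{-1/2}\|U\|_3^3\,d\tau\lesssim\theta^{-1/8}\|\psi\|_{H^1}^{9/4},\qquad\theta\ge1. \tag{2.8}
$$
This is (1.2), and Theorem 1.3(1) is proved.

### 2.3. Compactness and existence

For $\varphi\in L^2$, equation (2.1) gives
$$
\frac{d}{d\tau}\langle\tilde U(\tau),\varphi\rangle=-i\tau\langle F(U),e^{i\tau\Delta}\varphi\rangle. \tag{2.9}
$$
For $\varphi\in C_c^\infty$, the dispersive estimate and (2.8) therefore imply
$$
|\langle\tilde U(\tau)-\psi,\varphi\rangle|\lesssim\tau^{-1/8}\|\psi\|_{H^1}^{9/4}\|\varphi\|_1,\qquad\tau\ge1. \tag{2.10}
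$$

*Proof of Theorem 1.3(2).* Let $U_n$ correspond to $u_n$, so that $\psi_n\to\psi$ in $H^1$. By Lemma 2.1, the $U_n$ are bounded in $L^\infty(\mathbb R_+;H^1)$. By (2.9) and (2.10), the functions $\langle\tilde U_n(\cdot),\varphi\rangle$ are equicontinuous on the compact interval $[0,\infty]$ for each $\varphi\in C_c^\infty$.

After extracting a subsequence, there is thus a weakly continuous map $\tilde U:[0,\infty]\to H^1$, with $\tilde U(\infty)=\psi$, such that
$$
\tilde U_n(\tau_n)\rightharpoonup\tilde U(\tau_*)\quad\text{in }H^1\qquad\text{whenever }\tau_n\to\tau_*\in[0,\infty]. \tag{2.11}
$$
Let $U(\tau)=e^{i\tau\Delta}\tilde U(\tau)$. By Rellich's theorem, $U_n\to U$ in $L^3_{\rm loc}$, so $U$ solves (2.1). Uniqueness in $L^\infty_{\rm loc}H^1$ shows that $U\in C([0,\infty);H^1)$.

By Lemma 2.1 and lower semicontinuity, $\|\tilde U(\tau)\|_{H^1}\le\|\psi\|_{H^1}$. The weak convergence $\tilde U(\tau)\rightharpoonup\psi$ as $\tau\to\infty$ is therefore strong. Hence $U$ satisfies (2.3), and it corresponds to a solution with datum $u_0$. In particular, Lemma 2.1 applies to $U$.

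It remains to prove that the convergence in (2.11) is strong. The $L^2$ norms converge by conservation of mass. If $\tau_*<\infty$, then (2.4) for $U_n$, lower semicontinuity and Fatou's lemma give
$$
\limsup_n\|\nabla U_n(\tau_n)\|_2^2\le\|\nabla\psi\|_2^2-\frac{\tau_*}2\|U(\tau_*)\|_4^4-\frac12\int_{\tau_*}^\infty\|U\|_4^4\,d\tau .
$$
By (2.4) for $U$, the right-hand side equals $\|\nabla U(\tau_*)\|_2^2$. If $\tau_*=\infty$, the upper limit is at most $\|\nabla\psi\|_2^2$. In both cases the convergence in (2.11) is strong. Since $\tilde U$ is strongly continuous on $[0,\infty]$, we conclude that $\tilde U_n\to\tilde U$ uniformly in $H^1$. ∎

Applying this result to the solutions $u^{\varepsilon_n}$, with $\varepsilon_n\to0$, proves the existence statement of Theorem 1.3.

### 2.4. The loss of regularity is partial

*Proof of Theorem 1.3(3).* Constants may depend on $s$ and on a bound for $\|u_0\|_{X^s}$.

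We first consider $t\le1$. Let $\delta(t)=\tilde u(t)-u_0$, and let $P_L$ be the Fourier projection onto $\{|\xi|\le L\}$, with $L\ge1$. Conservation of mass gives $\|\delta\|_2^2=-2\operatorname{Re}\langle\delta,u_0\rangle$. We have
$$
\|u_0-P_Lu_0\|_2\lesssim L^{-s},\qquad \|e^{it\Delta}P_Lu_0\|_\infty\lesssim L^{\frac32-s}.
$$
Duhamel's formula and (1.2) therefore give
$$
\|\delta(t)\|_2^2\lesssim L^{-s}\|\delta(t)\|_2+t^{1/8}L^{\frac32-s}.
$$
With $L=t^{-1/(12+8s)}$, we obtain
$$
\|\delta(t)\|_2\lesssim t^{s/(12+8s)}\le t^{s/16},\qquad 0<t\le1. \tag{2.12}
$$

Let $\chi:\mathbb R^3\to[0,1]$ be smooth, equal to $0$ for $|y|\le1$ and to $1$ for $|y|\ge2$. For $N\ge1$, set $\chi_N=\chi(\cdot/N)$. By the definition of $\mathcal C$,
$$
\|u(t)-P_Nu(t)\|_2\le\|\chi_N\tilde U(\tau)\|_2,\qquad \|\chi_N\psi\|_2\lesssim N^{-s}.
$$
Fix $\theta\ge1$. For $\tau\ge\theta$, estimate (2.12) gives
$$
\|\chi_N\tilde U(\tau)\|_2\lesssim N^{-s}+\theta^{-s/16}.
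$$

To treat $\tau\le\theta$, let $V$ be an $H^1$ solution of (2.1) or of the free equation. The local conservation of mass implies
$$
\Big|\frac d{d\tau}\|\chi_NV\|_2^2\Big|\lesssim N^{-1}\|\chi_NV\|_2\|\nabla V\|_2 .
$$
We pass from $\tilde U(\theta)$ to $U(\theta)$ by the free flow, then to $U(\tau)$ by (2.1), and finally to $\tilde U(\tau)$ by the free flow. Each step takes time at most $\theta$, and the gradients stay bounded by Lemma 2.1. Each step thus changes $\|\chi_N\,\cdot\,\|_2$ by $O(\theta/N)$. It follows that
$$
\sup_{t\ge0}\|u(t)-P_Nu(t)\|_2\lesssim N^{-s}+\theta^{-s/16}+\theta N^{-1}.
$$
For $\theta=N^{16/(16+s)}$, the right-hand side is $O(N^{-s/(16+s)})$. Summing over dyadic $N$ finishes the proof. ∎

## 3. Generic well-posedness

### 3.1. Perturbative analysis around a free wave

**Definition 3.1.** A datum $u_0$ is *regular* if $\langle x\rangle^2u_0\in L^2$ and if both $e^{it\Delta}u_0$ and $e^{it\Delta}(|x|^2u_0)$ are bounded on $[0,1]\times\mathbb R^3$.

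Schwartz functions are regular. The definition does not require any derivative of $u_0$ to lie in $L^2$.

**Proposition 3.2 (Uniqueness).** *Every regular datum belongs to $\mathcal G$.*

*Proof.* Let $u$ be any solution with regular datum $u_0$. We show that $u$ is bounded in $L^6$ near $t=0$, which is enough for uniqueness. Constants may depend on $u_0$.

Set $Z=e^{i\tau\Delta}\psi$ and $W=U-Z$. We have $\Delta\psi=-\frac14\mathcal C(|x|^2u_0)$, so $\psi\in H^2$. Applying (2.2) to free solutions gives, for $\tau\ge1$,
$$
\|Z\|_\infty+\|\Delta Z\|_\infty\lesssim\tau^{-3/2},\qquad \|Z\|_4^4\lesssim\tau^{-3},\qquad \|Z\|_6\lesssim\tau^{-1}. \tag{3.1}
$$
For $\theta\ge1$, define
$$
Y(\theta)=\theta^{-2}+\sup_{\tau\ge\theta}\big(\|W(\tau)\|_{H^1}^2+\tau\|W(\tau)\|_4^4\big).
$$
This function is nonincreasing, and it is finite by Lemma 2.1 and (3.1).

**Step 1: relative energy.** Expanding the square and using Lemma 2.1, we get
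$$
\|W\|_{H^1}^2+\frac\tau2\|U\|_4^4\le2\|\psi\|_{H^1}^2-2\operatorname{Re}\langle\tilde U(\tau),(1-\Delta)\psi\rangle .
$$
The right-hand side tends to zero as $\tau\to\infty$, by (2.3). By (2.9), it therefore equals
$$
2\int_\tau^\infty\tau'\operatorname{Im}\langle F(U),(1-\Delta)Z\rangle\,d\tau' .
$$
We split $F(U)=F(Z)+(F(U)-F(Z))$. Since $\partial_\tau Z=i\Delta Z$,
$$
\operatorname{Im}\langle F(Z),(1-\Delta)Z\rangle=-\frac14\frac d{d\tau}\|Z\|_4^4 .
$$
After integration by parts, the contribution of $F(Z)$ is
$$
\frac\tau2\|Z(\tau)\|_4^4+\frac12\int_\tau^\infty\|Z\|_4^4\,d\tau'\lesssim\tau^{-2}.
$$
For the other term we use $|F(U)-F(Z)|\lesssim|W|^3+|Z|^2|W|$ and (3.1). The integrand is then bounded by $C(\tau'^{-1/2}\|W\|_3^3+\tau'^{-2}\|W\|_2)$. Finally, $\tau\|W\|_4^4\lesssim\tau\|U\|_4^4+\tau^{-2}$. Taking the supremum over $\tau\ge\theta$ yields
$$
Y(\theta)\lesssim\theta^{-2}+\theta^{-1}Y(\theta)^{1/2}+\int_\theta^\infty\tau^{-1/2}\|W\|_3^3\,d\tau. \tag{3.2}
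$$

**Step 2: the cubic term.** The function $W$ solves
$$
i\partial_\tau W+\Delta W=\tau F(W)+h,\qquad h=\tau\big(F(Z+W)-F(W)\big).
$$
We have $|h|\lesssim\tau(|Z||W|^2+|Z|^3)$. For $\tau\ge\theta$, (3.1) gives
$$
\|h(\tau)\|_2\lesssim\tau^{-1/2}\|W\|_4^2+\tau^{-2}\lesssim\tau^{-1}Y(\theta)^{1/2}.
$$
Proposition 2.3 thus applies on each interval $[2^k\theta,2^{k+1}\theta]$, $k\ge0$, with $Y=CY(\theta)$. Summing over $k$, we bound the last term of (3.2) by $C\theta^{-1/8}Y(\theta)^{9/8}$.

Since $Y(\theta)\le Y(1)$, this term is absorbed by the left-hand side of (3.2) when $\theta$ is large. Young's inequality then gives $Y(\theta)\lesssim\theta^{-2}$. By (2.2), (3.1) and Sobolev's inequality,
$$
\|u(t)\|_6=\tau\|U(\tau)\|_6\lesssim\tau\big(\|Z\|_6+\|\nabla W\|_2\big)\lesssim1,\qquad 0<t\le1.
$$

**Step 3: uniqueness.** Let $u_1,u_2$ be two solutions with datum $u_0$. Both lie in $C([0,1];L^2)\cap L^\infty([0,1];L^6)$, so they satisfy Duhamel's formula in $L^2$. On $[0,T]$, Strichartz's inequality for the admissible pair $(4,3)$ gives
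$$
\|u_1-u_2\|_{L^4L^3}\lesssim\|F(u_1)-F(u_2)\|_{L^{4/3}L^{3/2}}\lesssim T^{1/2}\|u_1-u_2\|_{L^4L^3}.
$$
The two solutions therefore agree for small $t$. By uniqueness for (2.1), they agree for all $t$. ∎

### 3.2. Randomized data

**Lemma 3.3.** *If $\langle x\rangle^2f\in H^s$ for some $s>0$, then $f^\omega$ is almost surely regular.*

*Proof.* Let $|\alpha|\le2$ and $h_k=x^\alpha\vartheta(D-k)f$. By Leibniz's rule in Fourier space, $h_k$ is a linear combination of the functions $(\partial^\beta\vartheta)(D-k)(x^{\alpha-\beta}f)$, $\beta\le\alpha$. Thus $\hat h_k$ is supported in a ball of fixed radius around $k$, and
$$
\sum_k\langle k\rangle^{2s}\|h_k\|_2^2<\infty .
$$
In particular, $x^\alpha f^\omega=\sum_kg_kh_k$ belongs to $L^2$ almost surely.

For dyadic $N\geq1$, let $z_N=\sum_{N\le\langle k\rangle<2N}g_k\,e^{it\Delta}h_k$. For $4<q<\infty$, the inequalities of Khinchin, Minkowski and Bernstein give
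$$
\|z_N\|_{L^q(\Omega\times[0,1]\times\mathbb R^3)}+N^{-2}\|\nabla_{t,x}z_N\|_{L^q(\Omega\times[0,1]\times\mathbb R^3)}\lesssim N^{-s}.
$$
On $[0,1]\times\mathbb R^3$ we have $\|z\|_{L^\infty}\lesssim\|z\|_{L^q}^{1-4/q}\|z\|_{W^{1,q}}^{4/q}$. Hence $\mathbb E\|z_N\|_{L^\infty}\lesssim N^{8/q-s}$. For $q>8/s$ this is summable in $N$, so $e^{it\Delta}(x^\alpha f^\omega)$ is almost surely bounded on $[0,1]\times\mathbb R^3$. ∎

### 3.3. The well-posedness set and the pathological set

*Proof of Theorem 1.4.* **(1)** By Theorem 1.3(2), every subsequence of $(u_n)$ has a further subsequence that converges to a solution with datum $u_0$. This solution must be $u$, so $d(u_n,u)\to0$.

If $u_0\in X^s$, then $\rho_\varepsilon*u_0\to u_0$ in $X^s$. Thus $u^\varepsilon\to u$ in $L^\infty(\mathbb R_+;L^2)$. By Theorem 1.3(3), these solutions are bounded in $L^\infty(\mathbb R_+;H^\sigma)$ for some $\sigma>s/17$. Interpolation gives the convergence in $L^\infty(\mathbb R_+;H^{s/17})$.

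**(2)** For an integer $M\ge1$, let $\mathcal N_M$ be the set of data that have two solutions at distance at least $1/M$. By Theorem 1.3(2), $\mathcal N_M$ is closed in $X$. Since every datum has a solution,
$$
\mathcal G=X\setminus\bigcup_{M\geq1}\mathcal N_M .
$$
So $\mathcal G$ is a $G_\delta$ subset of $X$, and $\mathcal G\cap X^s$ is a $G_\delta$ subset of $X^s$. By Proposition 3.2, both sets contain the Schwartz class, which is dense in $X$ and in $X^s$.

**(3)** This follows from Proposition 3.2 and Lemma 3.3.

**(4)** Let $\mathcal B_M$ be the set of $u_0\in X^s$ that have a solution with
$$
\sup_{0\le t\le1/M}\|u(t)\|_{H^s}\le M .
$$
This set is closed in $X^s$, by Theorem 1.3(2) and the lower semicontinuity of the $H^s$ norm.

We claim that $\mathcal B_M$ has empty interior. The data $u_0$ of Theorem 1.2 are dense in $X^s$, because $C_c^\infty$ is dense and the $b_k$ are supported in the unit ball. For such a datum, the functions $\rho_{\varepsilon_n}*u_0$ lie in $C_c^\infty$ and converge to $u_0$ in $X^s$. By Proposition 3.2, their only solutions are the classical ones $u^{\varepsilon_n}$. Theorem 1.2 then shows that $\rho_{\varepsilon_n}*u_0\notin\mathcal B_M$ for large $n$, which proves the claim.

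By Baire's theorem,
$$
\mathcal P=(\mathcal G\cap X^s)\setminus\bigcup_{M\geq1}\mathcal B_M
$$
is a dense $G_\delta$ subset of $X^s$. For $u_0\in\mathcal P$, the solution $u$ is unbounded in $H^s$ on every interval $[0,T]$. Suppose that $\sup_{[0,T]}\|u^\varepsilon\|_{H^s}$ stayed bounded along some sequence $\varepsilon\to0$. By (1) and lower semicontinuity, $u$ would be bounded in $H^s$ on $[0,T]$, a contradiction. ∎
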